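\documentclass[12pt,leqno]{amsart}
\usepackage{palatino}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.4in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{theorem}{Theorem}
\newtheorem*{theorem1}{Theorem 1}
\newtheorem*{theorem2}{Theorem 2}
\newtheorem*{theorem3}{Theorem 3}
\newtheorem*{theorem4}{Theorem 4}
\newtheorem*{theorem5}{Theorem 5}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title{Measurable Means and Medial Limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

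\begin{abstract}
We prove that every universally measurable mean on the integers commutes with integration, so the two definitions of a medial limit in current use are equivalent. More generally, a bounded finitely additive measure on any measurable space satisfies Fubini's theorem against every probability measure as soon as the inner integrals are always measurable. Likewise, every bounded universally measurable linear functional on a von Neumann algebra satisfies the barycentric formula. We deduce, without the Axiom of Choice, that several classical finitely additive measures yield non-measurable sets, and we show that the Hahn--Banach theorem fails for universally measurable functionals on $\ell^\infty$.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

A medial limit assigns a limit to every bounded sequence in such a way that the bounded convergence theorem remains true. To be precise, let $\nu$ be a mean on $\omega$, that is, a finitely additive probability measure defined on all sets of natural numbers.\footnote{We identify a bounded finitely additive measure with its integral, so $\nu$ is also a linear functional on $\ell^\infty$.} There are two things one can ask of $\nu$.

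\begin{quote}
(M) The function $\nu:\cP(\omega)=2^\omega\to[0,1]$ is universally measurable.
\end{quote}

\begin{quote}
(F) For every uniformly bounded sequence of measurable functions $f_n$ on a complete probability space $(X,\mu)$, the function $x\mapsto\int f_n(x)\,d\nu(n)$ is measurable and
$$\int\!\!\int f_n(x)\,d\nu(n)\,d\mu(x)=\int\!\!\int f_n(x)\,d\mu(x)\,d\nu(n).$$
\end{quote}

\noindent Clearly (F) implies (M). A free ultrafilter has neither property, by a theorem of Sierpi\'nski \cite{sierpinski}. The basic existence result is the following; see \cite{meyer} and 538S of \cite{fremlin}, and see \cite{christensen} for Christensen's independent construction of a universally measurable mean.

\begin{theorem} (Mokobodzki) Under the Continuum Hypothesis there is a mean on $\omega$ which vanishes on singletons and satisfies (F). \end{theorem}

Some hypothesis beyond $\mathsf{ZFC}$ is needed, even for (M), as Larson showed in \cite{larson}.

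\begin{theorem} (Larson) Under the Filter Dichotomy no mean on $\omega$ which vanishes on singletons satisfies (M). \end{theorem}

Both conditions are used as the definition of a medial limit. Work in set theory often takes (M), as in \cite{larson}, \cite{bl} and \cite{bmms}. Fremlin \cite{fremlin} takes (F), and (F) is what is needed in applications to mathematical finance \cite{nutz}, random walks \cite{bh} and Dixmier traces \cite{ponge}. The problem we consider is whether (M) implies (F). We know of no earlier proof, and of no counterexample under any set-theoretic hypothesis.

There is a classical reason to expect a counterexample. Condition (F) is the barycentric formula for the affine function $\nu$ on the compact convex set $[0,1]^\omega$, and measurable affine functions need not satisfy that formula (see \cite{choquet} and \cite{phelps}).

\begin{theorem} (Choquet) On the compact convex set of probability measures on $[0,1]$, the total mass of the atoms is a bounded affine Borel function which does not satisfy the barycentric formula.\footnote{It equals $1$ at every point mass, and it equals $0$ at Lebesgue measure, which is an average of point masses.} \end{theorem}

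We will show that nothing of this kind happens on the cube.

\begin{theorem1} Every universally measurable mean on $\omega$ satisfies (F). The same holds for bounded signed finitely additive measures. In particular, the two definitions of a medial limit are equivalent. \end{theorem1}

The argument is short. We may suppose that each $f_n$ has integral zero, and that the probability space carries finitely many measure-preserving bijections $T_s$ with a spectral gap. The gap allows us to solve
$$f_n=\sum_s\,(h_{s,n}-h_{s,n}\circ T_s)$$
almost everywhere, with a bound on $\|h_{s,n}\|_\infty$ that does not depend on $n$. The sum is finite, so a finitely additive measure in $n$ passes through it. By (M) the functions $H_s=\int h_{s,n}\,d\nu(n)$ are measurable, and each $H_s-H_s\circ T_s$ has integral zero.\footnote{Spectral gaps were used to prove the uniqueness of invariant means by Rosenblatt \cite{ros81}, Margulis \cite{mar80} and Sullivan \cite{sullivan}. Their use to write functions of integral zero as finite sums of differences appears in Rosenblatt's work on translation-invariant linear forms \cite{ros85}. In our setting $\nu$ has no invariance at all, and the group acts on the other variable.}

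If $\omega$ is replaced by an uncountable space, this argument leaves uncountably many exceptional null sets, which a finitely additive measure can detect. We get around this by solving the equation at every point, up to a uniformly small error and measurably in a parameter.\footnote{Passing from almost everywhere to everywhere is also the issue in the Borel Ruziewicz problem, recently solved by Slutsky \cite{slutsky}. We give a direct proof of the parametrized statement that we need; see Remark \ref{rem:credit}.} The result is that measurability implies Fubini's theorem in full generality.

\begin{theorem2} Let $\nu$ be a bounded finitely additive measure on a measurable space $(Y,\cY)$. The following are equivalent.
\begin{enumerate}
\item For every $E\in\cB([0,1])\otimes\cY$, the function $x\mapsto\nu(E_x)$ is Lebesgue measurable.
\item For every probability space $(X,\cX,\mu)$ and every bounded $\cX\otimes\cY$-measurable function $f$, both iterated integrals exist and
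$$\int\!\!\int f\,d\nu\,d\mu=\int\!\!\int f\,d\mu\,d\nu.$$
\end{enumerate}
\end{theorem2}

The difference between Theorem 1 and Choquet's example comes from the geometry of the preduals $\ell^1$ and $C[0,1]$. Using an idea of Ozawa \cite{ozawa}, we extend Theorem 1 to a large class of dual spaces, with no separability assumption.

\begin{theorem3} Let $X$ be a Banach space whose unit sphere is uniformly homeomorphic to a bounded subset of a Hilbert space. Then every element of $X^{**}$ which is universally measurable on the weak$^*$ compact unit ball of $X^*$ satisfies the barycentric formula there. In particular, this holds for every bounded universally measurable linear functional on a von Neumann algebra. \end{theorem3}

Our proof of Theorem 2 needs only the Axiom of Dependent Choice, so any failure of Fubini's theorem produces a non-measurable set. This adds to the constructions of such a set from a free ultrafilter \cite{sierpinski} and from the Hahn--Banach theorem \cite{fw}.

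\begin{theorem4} In $\mathsf{ZF+DC}$, the existence of any one of the following implies that there is a set of reals which is not Lebesgue measurable.
\begin{enumerate}
\item A mean on $\omega$ which does not satisfy (F).
\item A left invariant mean on the Borel sets of a compact metrizable group, other than Haar measure.
\item A left invariant mean on $L^\infty(G)$ which is not topologically left invariant, where $G$ is a locally compact Polish group.
\item A mean on all subsets of $\Q/\Z$ which vanishes on the nowhere dense sets.
\end{enumerate}
\end{theorem4}

We do not decide whether every mean on $\omega$ that vanishes on singletons yields a non-measurable set in $\mathsf{ZF+DC}$ (see \cite{ps} for background). Part (1) reduces that question to means satisfying (F).

Finally, Theorem 1 puts a limit on transfinite constructions such as Mokobodzki's. The following holds whether or not the Continuum Hypothesis does.

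\begin{theorem5} There is a bounded linear functional on a weak$^*$ closed subspace of $\ell^\infty$ which is weak$^*$ Borel and has no bounded universally measurable linear extension to $\ell^\infty$. \end{theorem5}

\section{Background and Universally Measurable Charges}

Sections 2, 3 and 4 are carried out in $\mathsf{ZF+DC}$. Probability measures are countably additive, and $\mu$-measurable means measurable for the completion of $\mu$. We write $\cB(X)$ for the Borel sets of $X$. The sections of a set $E\subseteq X\times Y$ are $E_x\subseteq Y$ and $E^y\subseteq X$.

\begin{defn} A \emph{charge} on a measurable space $(Y,\cY)$ is a bounded finitely additive function $\nu:\cY\to\R$. It extends uniquely to a bounded linear functional on the bounded measurable functions with the supremum norm, and $\|\nu\|$ denotes the norm of this functional. A \emph{mean} is a nonnegative charge with $\nu(Y)=1$.

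Let $(X,\cX,\mu)$ be a probability space and let $f$ be bounded and $\cX\otimes\cY$-measurable. We set
$$(\nu f)(x)=\nu(f(x,\cdot))\quad\mbox{and}\quad(\mu f)(y)=\int f(x,y)\,d\mu(x).$$
The function $\mu f$ is always $\cY$-measurable. We say that $\nu$ \emph{commutes with} $\mu$ if, for every such $f$, the function $\nu f$ is $\mu$-measurable and $\int\nu f\,d\mu=\nu(\mu f)$.
\end{defn}

\begin{defn}\label{def:um} A charge $\nu$ is \emph{universally measurable} if $x\mapsto\nu(E_x)$ is Lebesgue measurable for every $E\in\cB([0,1])\otimes\cY$. \end{defn}

The next two lemmas are routine. They justify the terminology, and they allow us to work on a probability space of our choosing.

\begin{lem}\label{lem:image} Let $\psi:X\to X'$ be a Borel map between Polish spaces, let $\mu$ be a Borel probability measure on $X$, and let $\mu'=\psi_*\mu$. A function $F:X'\to\R$ is $\mu'$-measurable if and only if $F\circ\psi$ is $\mu$-measurable. \end{lem}

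\begin{proof} The forward direction is clear. For the converse, suppose that $A\subseteq X'$ and that $\psi^{-1}(A)$ is $\mu$-measurable. By Lusin's theorem, $\psi^{-1}(A)$ is the union of a null set and countably many compact sets on each of which $\psi$ is continuous. The images of these compact sets form a $\sigma$-compact set $A_0\subseteq A$ with $\mu'(A_0)\geq\mu(\psi^{-1}(A))$. In the same way we get a $\sigma$-compact set $A_1\subseteq X'\setminus A$ with $\mu'(A_1)\geq1-\mu(\psi^{-1}(A))$. Hence $A$ is $\mu'$-measurable. Now apply this to the sets $A=\{F>t\}$. \end{proof}

\begin{lem}\label{lem:transfer} Let $\nu$ be a universally measurable charge on $(Y,\cY)$.
\begin{enumerate}
\item For every probability space $(X,\cX,\mu)$ and every bounded $\cX\otimes\cY$-measurable $f$, the function $\nu f$ is $\mu$-measurable.
\item If $\nu$ commutes with one atomless Borel probability measure on a Polish space, then it commutes with every probability measure.
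\end{enumerate}
\end{lem}

\begin{proof} Let $\mu$ and $f$ be as in (1). Since $f$ is measurable with respect to countably many rectangles, there are a measurable map $\varphi:X\to2^\omega$ and a bounded $\cB(2^\omega)\otimes\cY$-measurable function $f'$ with $f(x,y)=f'(\varphi(x),y)$. Let $\mu'=\varphi_*\mu$.

If $\lambda$ is any atomless Borel probability measure on a Polish space, there is a Borel map $\psi$ with $\psi_*\lambda=\mu'$ (use 17.41 of \cite{kechris} and a quantile function). Put $f''(z,y)=f'(\psi(z),y)$. Then
$$\nu f=(\nu f')\circ\varphi,\qquad\nu f''=(\nu f')\circ\psi,\qquad\mu f=\mu'f'=\lambda f''.$$

For (1), let $\lambda$ be Lebesgue measure on $[0,1]$. Since $f''$ is a uniform limit of simple functions, $\nu f''$ is Lebesgue measurable. By Lemma \ref{lem:image}, $\nu f'$ is $\mu'$-measurable, and so $\nu f$ is $\mu$-measurable. For (2), let $\lambda$ be the given measure. Then
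$$\int\nu f\,d\mu=\int\nu f'\,d\mu'=\int\nu f''\,d\lambda=\nu(\lambda f'')=\nu(\mu f),$$
as required. \end{proof}

\begin{rem} The sets $E\in\cB(X)\otimes\cP(\omega)$ correspond to the Borel maps $x\mapsto E_x$ from $X$ to $2^\omega$. By Lemma \ref{lem:transfer}, a charge on $\omega$ therefore satisfies Definition \ref{def:um} if and only if it is a universally measurable function on $2^\omega$, which is condition (M). Condition (F) says that it commutes with every probability measure. \end{rem}

\section{Expanders and Coboundaries I}

In this section we prove Theorem 1.

\begin{defn} A \emph{symmetric family} on a probability space is a finite family $(T_s)_{s\in S}$ of measure-preserving automorphisms, together with an involution $s\mapsto\bar s$ of $S$ such that $T_{\bar s}=T_s^{-1}$. Repetitions are allowed. We write $d=|S|$ and
$$Pg=\frac1d\sum_{s\in S}g\circ T_s.$$
The family is \emph{$\rho$-expanding} if $\|Pg\|_2\leq\rho\|g\|_2$ for every $g\in L^2$ of integral zero.
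\end{defn}

Expanding the squares, we see that a $\rho$-expanding family satisfies
\begin{equation}\label{eq:gap}
\frac1d\sum_s\|g-g\circ T_s\|_2^2=2\langle g-Pg,g\rangle\geq2(1-\rho)\,\Big\|g-\int g\Big\|_2^2
\end{equation}
for every $g\in L^2$.

Let $\Omega=\Z_2\times\Z_2$, where $\Z_2$ is the ring of $2$-adic integers, and let $\lambda$ be the Haar probability measure on $\Omega$. A set or a function has \emph{level $k$} if it factors through the finite quotient $(\Z/2^k\Z)^2$. Every clopen set and every locally constant function has some level. Let $\Gamma$ be the group of maps $x\mapsto Ax+b$ with $A\in\mathrm{SL}_2(\Z)$ and $b\in\Z^2$. Its elements are $\lambda$-preserving homeomorphisms of $\Omega$, and composition with them preserves the functions of level $k$.

\begin{thm}\label{thm:expander} (Margulis \cite{mar73}, Gabber--Galil \cite{gg}) For every $\rho>0$ there is a $\rho$-expanding symmetric family on $(\Omega,\lambda)$ consisting of elements of $\Gamma$. \end{thm}

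\begin{proof} Consider the four maps sending $(a,b)$ to
$$(a+2b,b),\quad(a+2b+1,b),\quad(a,b+2a),\quad(a,b+2a+1),$$
together with their inverses. For every $n$ they define an $8$-regular graph on $(\Z/n\Z)^2$ whose second largest eigenvalue is at most $5\sqrt2<8$ (Construction 8.1 and Theorem 8.2 of \cite{hlw}). Add eight copies of the identity. On the functions of level $k$ and integral zero, the resulting operator $P$ has its spectrum in $[0,\rho_0]$, where $\rho_0=(8+5\sqrt2)/16<1$. Locally constant functions are dense in $L^2(\lambda)$, so this family is $\rho_0$-expanding. The words of length $r$ in it form a symmetric family with averaging operator $P^r$, which is $\rho_0^r$-expanding. \end{proof}

The next lemma is the familiar dual form of Cheeger's inequality. What matters is that the bound does not depend on $k$.

\begin{lem}\label{lem:flow} Let $(T_s)_{s\in S}$ be a $\frac12$-expanding symmetric family in $\Gamma$. If $g$ has level $k$ and integral zero, then there are functions $h_s$ of level $k$ with
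$$g=\sum_s(h_s-h_s\circ T_s^{-1})\quad\mbox{and}\quad\|h_s\|_\infty\leq\frac2d\|g\|_\infty.$$
\end{lem}

\begin{proof} Let $A$ be a set of level $k$. Then $\|1_A-\lambda(A)\|_1=2\|1_A-\lambda(A)\|_2^2$, and $1_A-1_A\circ T_s$ takes its values in $\{-1,0,1\}$. So \eqref{eq:gap} gives
\begin{equation}\label{eq:cheeger}
\Big\|F-\int F\,d\lambda\Big\|_1\leq\frac2d\sum_s\|F-F\circ T_s\|_1
\end{equation}
for $F=1_A$. If $F\geq0$ has level $k$, then $F=\int_0^\infty1_{\{F>t\}}\,dt$ and
$$|F-F\circ T_s|=\int_0^\infty|1_{\{F>t\}}-1_{\{F>t\}}\circ T_s|\,dt.$$
Hence \eqref{eq:cheeger} holds for such $F$. Adding a constant, we get it for every $F$ of level $k$.

Let $V$ be the finite-dimensional space of functions of level $k$, and give $V^S$ the norm $\sum_s\|F_s\|_1$. Since $g$ has integral zero, \eqref{eq:cheeger} shows that
$$(F-F\circ T_s)_{s\in S}\mapsto\int gF\,d\lambda$$
is a well-defined linear functional on a subspace of $V^S$, of norm at most $\frac2d\|g\|_\infty$. Extend it to $V^S$ with the same norm. The extension is given by functions $h_s\in V$ which satisfy the stated bound. For every $F\in V$ we have
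$$\int gF\,d\lambda=\sum_s\int h_s\,(F-F\circ T_s)\,d\lambda=\int\sum_s(h_s-h_s\circ T_s^{-1})\,F\,d\lambda,$$
and the equation follows. \end{proof}

\begin{lem}\label{lem:ae} With the same family, if $g\in L^\infty(\lambda)$ has integral zero, then there are Borel functions $h_s$ with $|h_s|\leq\frac2d\|g\|_\infty$ everywhere and $g=\sum_s(h_s-h_s\circ T_s^{-1})$ almost everywhere. \end{lem}

\begin{proof} Apply Lemma \ref{lem:flow} to the conditional expectations $g_k$ of $g$ on the sets of level $k$. These converge to $g$ in $L^2(\lambda)$, and $\|g_k\|_\infty\leq\|g\|_\infty$. Along a subsequence the corresponding solutions converge weakly in $L^2(\lambda)$, and both the bound and the equation pass to the limit. \end{proof}

\begin{thm}\label{thm:omega} Every universally measurable charge on $\omega$ commutes with every probability measure. \end{thm}

\begin{proof} By Lemma \ref{lem:transfer} it is enough to show that such a charge $\nu$ commutes with $\lambda$. Let $f$ be a bounded Borel function on $\Omega\times\omega$. For each $n$, apply Lemma \ref{lem:ae} to $f(\cdot,n)-(\lambda f)(n)$. The bound is uniform in $n$, so we obtain bounded Borel functions $h_s$ on $\Omega\times\omega$. For all $x$ outside a single null set, and for all $n$,
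$$f(x,n)-(\lambda f)(n)=\sum_s\big(h_s(x,n)-h_s(T_s^{-1}x,n)\big).$$
Applying $\nu$ gives
$$\nu f-\nu(\lambda f)=\sum_s\big(\nu h_s-(\nu h_s)\circ T_s^{-1}\big)$$
almost everywhere. Each $\nu h_s$ is bounded and $\lambda$-measurable, so the right side has integral zero. \end{proof}

\begin{cor} There is a mean on $\omega$ which vanishes on singletons and satisfies (F) if and only if some universally measurable charge on $\omega$ is not countably additive. \end{cor}

\begin{proof} The forward direction is trivial. Given such a charge $\nu$, the charge $\nu_0=\nu-\sum_n\nu(\{n\})\delta_n$ is nonzero, is universally measurable, and vanishes on singletons. If $\nu_0(B)-\nu_0(\omega\setminus B)>\|\nu_0\|-\varepsilon$, then the variation $|\nu_0|$ is uniformly within $\varepsilon$ of the universally measurable function $A\mapsto\nu_0(A\cap B)-\nu_0(A\setminus B)$. So $|\nu_0|/\|\nu_0\|$ is a universally measurable mean which vanishes on singletons, and Theorem \ref{thm:omega} applies. \end{proof}

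\section{Expanders and Coboundaries II}

We now fix an arbitrary measurable space $(Y,\cY)$ and prove Theorem 2. Measurability on $\Omega\times Y$ refers to $\cB(\Omega)\otimes\cY$. In this section $\|f\|$ is the supremum of $|f|$ over all points.

\begin{defn} A \emph{coboundary} is a finite sum of functions of the form $h(x,y)-h(Tx,y)$, where $T\in\Gamma$ and $h$ is a bounded measurable function on $\Omega\times Y$. A set $O\subseteq\Omega\times Y$ is \emph{measurably open} if it is a countable union of rectangles $C\times B$ with $C$ clopen and $B\in\cY$. \end{defn}

Our goal is to show that $f-\lambda f$ is always a uniform limit of coboundaries. Lemma \ref{lem:flow} takes care of a locally constant approximation to $f$. The set where the approximation is poor will be covered by a measurably open set with small sections, using the following standard form of outer regularity.

\begin{lem}\label{lem:regular} For every measurable $E\subseteq\Omega\times Y$ and every $\delta>0$ there is a measurably open set $O\supseteq E$ with $\lambda(O^y\setminus E^y)<\delta$ for all $y$. \end{lem}

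\begin{proof} Let $\mathcal R$ be the class of measurable sets $E$ for which this holds for every $\delta$. It contains the finite unions of rectangles $C\times B$ as above, and these form an algebra which generates $\cB(\Omega)\otimes\cY$. The class $\mathcal R$ is closed under countable unions, since we may use $\delta2^{-n-1}$ for the $n$th set.

Suppose that $E_n\in\mathcal R$ decrease to $E$. Let $O_n$ work for $E_n$ and $\delta/2$, and let $Y_n$ be the set of $y$ for which $n$ is least with $\lambda(E_n^y\setminus E^y)<\delta/2$. The sets $Y_n$ form a measurable partition of $Y$, and $\bigcup_n\big(O_n\cap(\Omega\times Y_n)\big)$ works for $E$ and $\delta$. The monotone class theorem completes the proof. \end{proof}

The main step is to rank the points of a small open set so that nearly all the neighbors of each point have strictly higher rank. Let $R$ be the set $\omega\times\Z$, ordered lexicographically, with a largest element $\infty$ added.

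\begin{lem}\label{lem:rank} Let $0<\eta\leq1$, and let $(T_s)_{s\in S}$ be an $\frac\eta4$-expanding symmetric family in $\Gamma$. Let $O$ be measurably open with $\lambda(O^y)\leq\eta/4$ for all $y$. Then there is a measurable function $r:\Omega\times Y\to R$ such that $r<\infty$ on $O$ and, for every $(x,y)\in\Omega\times Y$,
\begin{equation}\label{eq:rank}
\big|\{s\in S\ |\ r(T_sx,y)<\infty\mbox{ and }r(T_sx,y)\leq r(x,y)\}\big|\leq2\eta d.
\end{equation}
\end{lem}

\begin{proof} For a clopen set $A\subseteq\Omega$ let
$$N(A)=\{x\ |\ P1_A(x)>\eta\}.$$
Thus $x\notin N(A)$ means that $T_sx\in A$ for at most $\eta d$ values of $s$. The operation $N$ is monotone and preserves level $k$. If $\lambda(A)\leq\eta/2$, then $P1_A-\lambda(A)>\eta/2$ on $N(A)$, so Chebyshev's inequality gives
\begin{equation}\label{eq:shrink}
\lambda(N(A))\leq\frac4{\eta^2}\,\|P(1_A-\lambda(A))\|_2^2\leq\frac14\lambda(A).
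\end{equation}

Let $U$ have level $k$ and measure at most $\eta/4$. Set $A_0=U$ and $A_{j+1}=U\cup N(A_j)$. These sets increase and have level $k$, so they are eventually equal to a set $W(U)$. By \eqref{eq:shrink} and induction, $\lambda(A_j)\leq2\lambda(U)$ for all $j$. Therefore
$$U\subseteq W(U),\qquad N(W(U))\subseteq W(U),\qquad\lambda(W(U))\leq\eta/2,$$
and $W(U)$ is monotone in $U$. The iterates $N^j(W(U))$, for $j\geq0$, decrease and have level $k$. By \eqref{eq:shrink} their measures tend to zero, so they are eventually empty.

Write $O$ as a union of a sequence of rectangles with clopen first factors. Fix $y$, and let $U_n$ be the section at $y$ of the union of the first $n$ rectangles. Put $W_n=W(U_n)$, so that $W_0=\emptyset$ and the sets $W_n$ increase. If $x$ belongs to no $W_n$, set $r(x,y)=\infty$. Otherwise set
$$r(x,y)=(n,-j),$$
where $n$ is least with $x\in W_n$ and $j$ is greatest with $x\in N^j(W_n)$. For each $n$, the set $U_n$ is a measurable function of $y$ with finitely many values. Hence $r$ is measurable. Clearly $r<\infty$ on $O$.

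It remains to check \eqref{eq:rank}. Suppose first that $r(x,y)=\infty$. Since $S$ is finite, those points $T_sx$ whose rank is not $\infty$ all lie in a single $W_n$. As $x\notin W_n\supseteq N(W_n)$, this happens for at most $\eta d$ values of $s$.

Now suppose that $r(x,y)=(n,-j)$, so $n\geq1$. If $r(T_sx,y)\leq r(x,y)$, then $T_sx\in W_{n-1}$ or $T_sx\in N^j(W_n)$. The first alternative holds for at most $\eta d$ values of $s$, because $x\notin W_{n-1}\supseteq N(W_{n-1})$. So does the second, because $x\notin N^{j+1}(W_n)$. \end{proof}

\begin{lem}\label{lem:drain} Let $0<\eta\leq1$, and let $O$ be measurably open with $\lambda(O^y)\leq\eta/4$ for all $y$. If $u$ is bounded, measurable and zero outside $O$, then there is a coboundary $c$ with $\|u-c\|\leq4\eta\|u\|$. \end{lem}

\begin{proof} Take an $\frac\eta4$-expanding family from Theorem \ref{thm:expander}, and take $r$ from Lemma \ref{lem:rank}. Define
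$$h_s(x,y)=\begin{cases}u(x,y)/d&\mbox{if }r(T_sx,y)>r(x,y),\\0&\mbox{otherwise,}\end{cases}$$
and let $c(x,y)=\sum_s\big(h_s(x,y)-h_s(T_s^{-1}x,y)\big)$.

If $u(x,y)\neq0$ then $r(x,y)<\infty$, so by \eqref{eq:rank} the first case in the definition of $h_s(x,y)$ applies for all but at most $2\eta d$ values of $s$. Hence, at every point,
$$\Big|u(x,y)-\sum_sh_s(x,y)\Big|\leq2\eta\|u\|.$$
On the other hand, $h_s(T_s^{-1}x,y)\neq0$ implies $r(T_{\bar s}x,y)<r(x,y)$. By \eqref{eq:rank} this holds for at most $2\eta d$ values of $s$, whether or not $r(x,y)=\infty$. So $|\sum_sh_s(T_s^{-1}x,y)|\leq2\eta\|u\|$, and the two estimates give the lemma. \end{proof}

\begin{thm}\label{thm:cob} For every bounded measurable $f$ on $\Omega\times Y$, the function $f(x,y)-(\lambda f)(y)$ is a uniform limit of coboundaries. \end{thm}

\begin{proof} We may assume that $\|f\|\leq1$. Fix $0<\varepsilon\leq1$. Enumerate the locally constant functions on $\Omega$ with rational values in $[-1,1]$. For each $y$, let $g_y$ be the first of them with
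$$\lambda(\{x\ |\ |f(x,y)-g_y(x)|>\varepsilon\})<\varepsilon/8.$$
Such a function exists, and $y\mapsto g_y$ is a measurable map into a countable set. Thus $g(x,y)=g_y(x)$ is measurable, and $\|\lambda g-\lambda f\|\leq2\varepsilon$.

Fix a $\frac12$-expanding family, and apply Lemma \ref{lem:flow} once to each of the countably many functions $g_y-\int g_y\,d\lambda$. The solutions are uniformly bounded, so together they form bounded measurable functions on $\Omega\times Y$. Hence $c_1=g-\lambda g$ is a coboundary.

By Lemma \ref{lem:regular} there is a measurably open set $O\supseteq\{|f-g|>\varepsilon\}$ with $\lambda(O^y)\leq\varepsilon/4$ for all $y$. Let $u=(f-g)1_O$. Then $\|u\|\leq2$ and $\|f-g-u\|\leq\varepsilon$. By Lemma \ref{lem:drain} there is a coboundary $c_2$ with $\|u-c_2\|\leq8\varepsilon$. Finally,
$$f-\lambda f-(c_1+c_2)=(f-g-u)+(u-c_2)+(\lambda g-\lambda f),$$
and the right side has norm at most $11\varepsilon$. \end{proof}

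\begin{thm}\label{thm:main} A charge on $(Y,\cY)$ is universally measurable if and only if it commutes with every probability measure. \end{thm}

\begin{proof} The reverse implication holds by definition. Suppose that $\nu$ is universally measurable. If $c(x,y)=h(x,y)-h(Tx,y)$, then $\nu c=\nu h-(\nu h)\circ T$, where $\nu h$ is bounded and $\lambda$-measurable by Lemma \ref{lem:transfer}. So the linear functional $f\mapsto\int\nu f\,d\lambda$ vanishes on coboundaries. It is bounded by $\|\nu\|\,\|f\|$, so by Theorem \ref{thm:cob} it vanishes on $f-\lambda f$ for every bounded measurable $f$. That is,
$$\int\nu f\,d\lambda=\nu(\lambda f).$$
Thus $\nu$ commutes with $\lambda$, and Lemma \ref{lem:transfer} completes the proof. \end{proof}

\begin{rem}\label{rem:credit} The proof of Lemma \ref{lem:rank} closes a small set under the addition of overloaded vertices and then peels it in layers. These are familiar devices in the theory of expanders; compare the on-line routing arguments in \cite{ffp} and the applications surveyed in \cite{hlw}. When $Y$ is a point, Theorem \ref{thm:cob} implies that $\lambda$ is the only $\Gamma$-invariant mean on the Borel sets of $\Omega$. This is a profinite analogue of the theorem of Slutsky \cite{slutsky}, which we have not used. \end{rem}

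\section{The Case of Dual Banach Spaces}

In this section we work in $\mathsf{ZFC}$ and prove Theorem 3. Banach spaces are real; the complex case follows by taking real and imaginary parts.

\begin{defn} Let $X$ be a Banach space and let $K$ be the unit ball of $X^*$ with the weak$^*$ topology. The \emph{barycenter} of a Radon probability measure $\mu$ on $K$ is the point $b\in K$ with $\langle b,a\rangle=\int\langle x^*,a\rangle\,d\mu(x^*)$ for all $a\in X$. A functional $m\in X^{**}$ is \emph{universally measurable} if its restriction to $K$ is $\mu$-measurable for every such $\mu$. It satisfies the \emph{barycentric formula} if in addition $m(b)=\int m\,d\mu$ for every such $\mu$. \end{defn}

We need a vector-valued form of \eqref{eq:cheeger}. The method of transferring a spectral gap through a uniform embedding into Hilbert space is due to Ozawa \cite{ozawa}. We include a proof of the form we use.

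\begin{lem}\label{lem:poincare} Suppose that the unit sphere of $X$ is uniformly homeomorphic to a bounded subset of a Hilbert space $H$. Let $(T_s)_{s\in S}$ be a $\rho$-expanding symmetric family on a probability space $(Z,\zeta)$, with $\rho<1$. Then there is a constant $C$ such that every simple function $F:Z\to X$ satisfies
$$\Big\|F-\int F\,d\zeta\Big\|_1\leq C\sum_s\|F-F\circ T_s\|_1.$$
\end{lem}

\begin{proof} Let $\psi$ be the given map from the sphere into $H$. Define $\Phi:X\to\R\oplus H$ by $\Phi(tu)=\sqrt t\,(1,\psi(u))$ for $t\geq0$ and $\|u\|=1$. Put
$$D(a,b)=\|a-b\|\quad\mbox{and}\quad D'(a,b)=\|\Phi(a)-\Phi(b)\|^2.$$

We claim that for bounded sequences $a_n=t_nu_n$ and $b_n=t_n'u_n'$ we have $D(a_n,b_n)\to0$ if and only if $D'(a_n,b_n)\to0$. Passing to subsequences, we may assume that $t_n\to t$ and $t_n'\to t'$. Either condition implies $t=t'$. If $t=t'=0$, both conditions hold. If $t=t'>0$, they say respectively that $\|u_n-u_n'\|\to0$ and that $\|\psi(u_n)-\psi(u_n')\|\to0$, and these are equivalent. This proves the claim.

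Both $D$ and $D'$ are positively homogeneous of degree one and bounded on the set where $\|a\|+\|b\|=1$. By the claim, on that set each of them is uniformly small wherever the other is small enough. So for every $\varepsilon>0$ there is $C_\varepsilon>0$ such that, for all $a,b\in X$,
\begin{align*}
D(a,b)&\leq\varepsilon(\|a\|+\|b\|)+C_\varepsilon D'(a,b),\\
D'(a,b)&\leq\varepsilon(\|a\|+\|b\|)+C_\varepsilon D(a,b).
\end{align*}

Let $\kappa=1/(1-\rho)$. Applying \eqref{eq:gap} to the coordinates of $\Phi\circ F$ gives
$$\int\!\!\int D'(F(z),F(z'))\,d\zeta\,d\zeta\leq\frac\kappa d\sum_s\int D'(F,F\circ T_s)\,d\zeta.$$
We may assume that $\int F\,d\zeta=0$. Then for all $\varepsilon,\delta>0$,
\begin{align*}
\|F\|_1&\leq\int\!\!\int D(F(z),F(z'))\,d\zeta\,d\zeta\\
&\leq2\varepsilon\|F\|_1+\kappa C_\varepsilon\Big(2\delta\|F\|_1+\frac{C_\delta}d\sum_s\|F-F\circ T_s\|_1\Big).
\end{align*}
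Take $\varepsilon=1/8$ and $\delta=1/(8\kappa C_\varepsilon)$, and move the terms containing $\|F\|_1$ to the left side. \end{proof}

\begin{thm}\label{thm:banach} Suppose that the unit sphere of $X$ is uniformly homeomorphic to a bounded subset of a Hilbert space. Then every universally measurable $m\in X^{**}$ satisfies the barycentric formula. \end{thm}

\begin{proof} Let $\mu$ be a Radon probability measure on $K$ with barycenter $b$. Let $\Lambda$ be the free group on two generators, acting by shifts on the product probability space $(K^\Lambda,\mu^\Lambda)$. Choose an orthonormal basis of $L^2(\mu)$ which contains the constant $1$. The nonconstant finite products of basis elements in distinct coordinates form an orthonormal basis for the functions of integral zero in $L^2(\mu^\Lambda)$. Since $\Lambda$ is torsion-free, it permutes this basis freely. The representation on these functions is therefore a multiple of the regular representation. In the regular representation the average of the two generators and their inverses has norm $\sqrt3/2$, by Kesten's theorem \cite{kesten}. So these four shifts form a $\frac{\sqrt3}2$-expanding family.

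To avoid exceptional null sets, we pass to the Stone space $Z$ of the measure algebra of $\mu^\Lambda$. It carries a Radon probability measure $\zeta$ of full support with
$$C(Z)=L^\infty(\zeta)\cong L^\infty(\mu^\Lambda).$$
The four shifts induce a $\frac{\sqrt3}2$-expanding symmetric family $(T_s)_{s\in S}$ of homeomorphisms of $(Z,\zeta)$. One coordinate of $K^\Lambda$ gives a unital homomorphism $C(K)\to C(Z)$, and hence a continuous map $p:Z\to K$ with $p_*\zeta=\mu$.

Let $V$ be the space of locally constant functions from $Z$ to $X$, with the norm $\|\cdot\|_1$. Every $L\in V^*$ has the form
$$L(F)=\int\langle h,F\rangle\,d\zeta$$
for a bounded weak$^*$ continuous map $h:Z\to X^*$. Indeed, for $a\in X$ the functional $\varphi\mapsto L(\varphi a)$ extends to $L^1(\zeta)$ with norm at most $\|L\|\|a\|$. It is represented by a unique $h^a\in C(Z)$, which depends linearly on $a$, and we set $\langle h(z),a\rangle=h^a(z)$.

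By Lemma \ref{lem:poincare}, the map
$$(F-F\circ T_s)_{s\in S}\mapsto\int\langle p-b,F\rangle\,d\zeta=\int\Big\langle p,F-\int F\,d\zeta\Big\rangle\,d\zeta$$
is a well-defined bounded linear functional on a subspace of $V^S$. Extend it by the Hahn--Banach theorem. As in Lemma \ref{lem:flow}, we obtain bounded weak$^*$ continuous maps $h_s:Z\to X^*$ such that the two sides of
\begin{equation}\label{eq:vector}
p-b=\sum_s(h_s-h_s\circ T_s^{-1})
\end{equation}
define the same functional on $V$. Both sides are weak$^*$ continuous and $\zeta$ has full support, so \eqref{eq:vector} holds at every point of $Z$.

Each $(h_s)_*\zeta$ is a Radon measure on a multiple of $K$. Hence $m\circ h_s$ is bounded and $\zeta$-measurable. Applying $m$ to \eqref{eq:vector} and integrating, we get $\int m\,d\mu-m(b)=0$. \end{proof}

\begin{cor} Every universally measurable $m\in X^{**}$ satisfies the barycentric formula if $X$ is a closed subspace of
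\begin{enumerate}
\item the predual of a von Neumann algebra, or
\item a separable Banach lattice of finite cotype.
\end{enumerate}
\end{cor}

\begin{proof} The hypothesis of Theorem \ref{thm:banach} passes to subspaces. For a von Neumann algebra $M$, the noncommutative Mazur map is a uniform homeomorphism from the unit sphere of $M_*=L_1(M)$ onto the unit sphere of the Hilbert space $L_2(M)$; see Raynaud \cite{raynaud} and Ricard \cite{ricard}. The unit sphere of a separable Banach lattice of finite cotype is uniformly homeomorphic to that of a Hilbert space, by the theorem of Odell and Schlumprecht \cite{os} as extended by Chaatit \cite{chaatit}. \end{proof}

\section{Non-Measurable Sets and Counterexamples}

The next three results are theorems of $\mathsf{ZF+DC}$.

\begin{prop}\label{prop:invariant} Let $\nu$ be a universally measurable left invariant mean on the Borel sets of a Polish group $G$. For every bounded Borel function $\varphi$ and every Borel probability measure $\mu$ on $G$ we have $\nu(\mu*\varphi)=\nu(\varphi)$, where
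$$(\mu*\varphi)(y)=\int\varphi(g^{-1}y)\,d\mu(g).$$
If $G$ is compact, then $\nu$ is Haar measure. \end{prop}

\begin{proof} Let $f(g,y)=\varphi(g^{-1}y)$. By invariance $\nu f$ is the constant $\nu(\varphi)$, while $\mu f=\mu*\varphi$. So the first assertion follows from Theorem \ref{thm:main}. If $G$ is compact and $\mu$ is its Haar measure, then $\mu*\varphi$ is the constant $\int\varphi\,d\mu$. \end{proof}

\begin{prop}\label{prop:nwd} No universally measurable mean on $\cP(\Q/\Z)$ vanishes on all nowhere dense sets. \end{prop}

\begin{proof} Let $C\subseteq\R/\Z$ be closed and nowhere dense, with Lebesgue measure $1/2$. Let
$$E=\{(x,q)\in\R/\Z\times\Q/\Z\ |\ q-x\in C\}.$$
Every $E_x$ is nowhere dense in $\Q/\Z$, and every $E^q$ has measure $1/2$. If $\nu$ vanishes on the nowhere dense sets, the two iterated integrals of $1_E$ are $0$ and $1/2$. By Theorem \ref{thm:main}, $\nu$ is not universally measurable. \end{proof}

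\begin{thm} Assume that all sets of reals are Lebesgue measurable. Then every charge on every measurable space commutes with every probability measure, and none of the objects listed in Theorem 4 exists. \end{thm}

\begin{proof} Under the hypothesis every charge satisfies Definition \ref{def:um}, so Theorem \ref{thm:main} gives the first assertion and rules out (1). Proposition \ref{prop:invariant} rules out (2). It also rules out (3), since a mean on $L^\infty(G)$ induces a mean on the Borel sets, and topological left invariance is the identity $\nu(\mu*\varphi)=\nu(\varphi)$ for absolutely continuous $\mu$. Proposition \ref{prop:nwd} rules out (4). \end{proof}

We return to $\mathsf{ZFC}$ for the counterexamples.

\begin{rem} Three natural strengthenings of Theorems 1 and 2 fail.

First, Theorem 2 does not hold for one function at a time. If $\nu$ is an ultrafilter on $\Q/\Z$ containing all dense open sets, then both iterated integrals of the function $1_E$ in Proposition \ref{prop:nwd} exist, and they differ.

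Second, in Theorem 1 it is not enough that $\nu$ be measurable for the coin-tossing measure on $2^\omega$. An ultrafilter limit of the densities $|A\cap n|/n$ has this property by the law of large numbers. It is not universally measurable \cite{bl}, and so it does not satisfy (F).

Third, one of the two measures must be countably additive. If $\nu$ is a medial limit, the iterated integrals of $\{(n,k)\ |\ n<k\}$ with respect to two copies of $\nu$ are $1$ and $0$. \end{rem}

Choquet's example shows that Theorem \ref{thm:banach} fails for $X=C[0,1]$. Combined with Theorem 1, it gives Theorem 5.

\begin{thm} There are a weak$^*$ closed subspace $M\subseteq\ell^\infty$ and a bounded weak$^*$ Borel linear functional on $M$ which has no bounded universally measurable linear extension to $\ell^\infty$. \end{thm}

\begin{proof} Let $(\varphi_n)$ be dense in the unit ball of $C[0,1]$. For a finite signed Borel measure $\sigma$ on $[0,1]$, let
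$$J\sigma=\Big(\int\varphi_n\,d\sigma\Big)_{n<\omega}.$$
The map $J$ is the adjoint of a quotient map $\ell^1\to C[0,1]$. It is therefore an isometry and a weak$^*$ homeomorphism onto a weak$^*$ closed subspace $M$. Define
$$m(J\sigma)=\sum_{t\in[0,1]}\sigma(\{t\}).$$
This is a bounded linear functional. It is Borel on the positive measures by Choquet's theorem, and the maps $\sigma\mapsto\sigma^{\pm}$ are Borel, so it is Borel on $M$.

Suppose that a universally measurable charge $\nu$ on $\omega$ extends $m$. Let $f(t,n)=\varphi_n(t)$, and let $\mu$ be Lebesgue measure. Then $(\nu f)(t)=m(J\delta_t)=1$ for every $t$, whereas $\nu(\mu f)=m(J\mu)=0$. This contradicts Theorem \ref{thm:omega}. \end{proof}

\begin{thebibliography}{99}

\bibitem{bh} M. Bj\"orklund and T. Hartnick, \emph{Biharmonic functions on groups and limit theorems for quasimorphisms along random walks}, Geom. Topol. 15 (2011), 123--143.

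\bibitem{bmms} P. Borodulin-Nadzieja, A. Mart\'inez-Celis, A. Morawski and J. \'Swierczy\'nska, \emph{On the Rudin--Blass ordering of measures}, arXiv:2504.14678.

\bibitem{bl} J. Brendle and P. B. Larson, \emph{Ultrafilter limits of asymptotic density are not universally measurable}, RIMS K\^oky\^uroku 1686 (2010).

\bibitem{chaatit} F. Chaatit, \emph{On uniform homeomorphisms of the unit spheres of certain Banach lattices}, Pacific J. Math. 168 (1995), 11--31.

\bibitem{choquet} G. Choquet, \emph{Remarques \`a propos de la d\'emonstration de l'unicit\'e de P.-A. Meyer}, S\'eminaire Brelot--Choquet--Deny 6 (1962), expos\'e 8.

\bibitem{christensen} J. P. R. Christensen, \emph{Topology and Borel Structure}, North-Holland, 1974.

\bibitem{ffp} P. Feldman, J. Friedman and N. Pippenger, \emph{Wide-sense nonblocking networks}, SIAM J. Discrete Math. 1 (1988), 158--173.

\bibitem{fw} M. Foreman and F. Wehrung, \emph{The Hahn--Banach theorem implies the existence of a non-Lebesgue measurable set}, Fund. Math. 138 (1991), 13--19.

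\bibitem{fremlin} D. H. Fremlin, \emph{Measure Theory, Vol. 5: Set-Theoretic Measure Theory}, Torres Fremlin, 2008.

\bibitem{gg} O. Gabber and Z. Galil, \emph{Explicit constructions of linear-sized superconcentrators}, J. Comput. System Sci. 22 (1981), 407--420.

\bibitem{hlw} S. Hoory, N. Linial and A. Wigderson, \emph{Expander graphs and their applications}, Bull. Amer. Math. Soc. 43 (2006), 439--561.

\bibitem{kechris} A. S. Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.

\bibitem{kesten} H. Kesten, \emph{Symmetric random walks on groups}, Trans. Amer. Math. Soc. 92 (1959), 336--354.

\bibitem{larson} P. B. Larson, \emph{The Filter Dichotomy and medial limits}, J. Math. Log. 9 (2009), 159--165.

\bibitem{mar73} G. A. Margulis, \emph{Explicit constructions of expanders}, Problemy Peredachi Informatsii 9 (1973), no. 4, 71--80.

\bibitem{mar80} G. A. Margulis, \emph{Some remarks on invariant means}, Monatsh. Math. 90 (1980), 233--235.

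\bibitem{meyer} P.-A. Meyer, \emph{Limites m\'ediales, d'apr\`es Mokobodzki}, S\'eminaire de Probabilit\'es VII, Lecture Notes in Math. 321, Springer, 1973, 198--204.

\bibitem{nutz} M. Nutz, \emph{Superreplication under model uncertainty in discrete time}, Finance Stoch. 18 (2014), 791--803.

\bibitem{os} E. Odell and Th. Schlumprecht, \emph{The distortion problem}, Acta Math. 173 (1994), 259--281.

\bibitem{ozawa} N. Ozawa, \emph{A note on non-amenability of $B(\ell_p)$ for $p=1,2$}, Internat. J. Math. 15 (2004), 557--565.

\bibitem{phelps} R. R. Phelps, \emph{Lectures on Choquet's Theorem}, second edition, Lecture Notes in Math. 1757, Springer, 2001.

\bibitem{ps} D. Pincus and R. M. Solovay, \emph{Definability of measures and ultrafilters}, J. Symbolic Logic 42 (1977), 179--190.

\bibitem{ponge} R. Ponge, \emph{Connes' integration and Weyl's laws}, arXiv:2107.01242.

\bibitem{raynaud} Y. Raynaud, \emph{On ultrapowers of non commutative $L_p$ spaces}, J. Operator Theory 48 (2002), 41--68.

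\bibitem{ricard} \'E. Ricard, \emph{H\"older estimates for the noncommutative Mazur maps}, Arch. Math. (Basel) 104 (2015), 37--45.

\bibitem{ros81} J. Rosenblatt, \emph{Uniqueness of invariant means for measure-preserving transformations}, Trans. Amer. Math. Soc. 265 (1981), 623--636.

\bibitem{ros85} J. Rosenblatt, \emph{Translation-invariant linear forms on $L_p(G)$}, Proc. Amer. Math. Soc. 94 (1985), 226--228.

\bibitem{sierpinski} W. Sierpi\'nski, \emph{Fonctions additives non compl\`etement additives et fonctions non mesurables}, Fund. Math. 30 (1938), 96--99.

\bibitem{slutsky} K. Slutsky, \emph{The Borel Ruziewicz problem}, arXiv:2611.24066.

\bibitem{sullivan} D. Sullivan, \emph{For $n>3$ there is only one finitely additive rotationally invariant measure on the $n$-sphere defined on all Lebesgue measurable subsets}, Bull. Amer. Math. Soc. 4 (1981), 121--123.

\end{thebibliography}

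\end{document}
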